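\documentclass{amsart}
\usepackage{amscd,amssymb,amsmath}

\newtheorem{maintheorem}{Theorem}
\newtheorem{maincorollary}{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\makeatletter\let\c@equation=\c@theorem\makeatother
\numberwithin{equation}{section}

\newcommand{\A}{\mathcal A}
\newcommand{\I}{\mathcal I}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\Cok}{\mathrm{Cok}}
\newcommand{\Spin}{\mathit{Spin}}
\newcommand{\Map}{\operatorname{Map}}
\newcommand{\res}{\operatorname{res}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\fib}{\operatorname{fib}}
\newcommand{\xr}{\xrightarrow}

\begin{document}

\title{Torus fixed points and the units of the sphere spectrum}
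\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the spectrum $sl_1S$ that classifies oriented stable spherical fibrations. Using torus fixed points of the sphere, we construct at each prime a map of spectra $sl_1S\to S$ and prove that it identifies the multiplicative and the additive infinite loop structures on the cokernel of $J$. It follows that $sl_1S$ is a homotopy pullback of the sphere and two image of $J$ spectra. We apply this to the classification of the $E_\infty$ maps that give rise to commutative Thom spectra.
\end{abstract}

\maketitle

\section{Introduction}

A commutative Thom spectrum $T(f)$ is specified by an $E_\infty$ map $f\colon A\to BF$ into the classifying space for stable spherical fibrations \cite{MQR}. When $A$ is grouplike and $f$ is oriented, this amounts to a connective spectrum $\mathbf A$ and a map $\mathbf A\to\Sigma sl_1S$, where $sl_1S$ is the spectrum associated to the monoid $SF$ of stable self-maps of degree one of the sphere. Schlichtkrull \cite{Sch} expressed the higher topological Hochschild homology of $T(f)$ in terms of $T(f)$ and $\mathbf A$. The cohomology theory in which $f$ lives is much less accessible. The space $SF$ is equivalent to $Q_0S^0$, but its infinite loop structure comes from multiplication, and it differs from the additive one.

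At each prime, Sullivan split the space $SF$ into the image of $J$ and the cokernel of $J$. Tornehave showed that at odd primes this is a splitting of infinite loop spaces, see \cite[VIII.4]{MQR}. The first factor can be described by $K$-theory. The second factor carries most of the stable stems, and it has two infinite loop structures, one from $SF$ and one from $Q_0S^0$. Their homology operations were studied by Madsen \cite{Ma} and May \cite{CLM}. The two spectra are known to agree after $K(n)$-localization, by Bousfield and Kuhn \cite{Bo2,Ku2}, and in each range of degrees $[n,2n-1]$, see \cite{MS}. To our knowledge it has remained open whether they are equivalent.

We prove that they are. Since $sl_1S$ is the product of its completions, we fix a prime $p$ and from now on write $S$ for the $p$-complete sphere. Let $L$ be its $K(1)$-localization. Let $c$ and $c_\otimes$ be the $0$-connected covers of the fibers of $S\to L$ and $sl_1S\to gl_1L$. These are the additive and the multiplicative cokernel of $J$ spectra.

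\begin{maintheorem}\label{main}
For every prime $p$ there is a map of spectra $\ell\colon sl_1S\to S$ that restricts to an equivalence
$$
c_\otimes\xr{\ \sim\ }c.
$$
\end{maintheorem}

This leads to a description of all of $sl_1S$. Define the image of $J$ spectra by the cofiber sequences
$$
c\to S\to j,\qquad c_\otimes\to sl_1S\to j_\otimes .
$$
They are connective covers of $L$ and $gl_1L$, up to an adjustment of $\pi_0$ and $\pi_1$ when $p=2$. The $K(1)$-localization of $j_\otimes$ is a map $\kappa\colon j_\otimes\to L$ that is an isomorphism on homotopy groups in degrees at least three (Lemma \ref{kappa}). For $p=2$, let $\varepsilon$ be the element of order two in $\pi_0L\cong\Z_2\oplus\Z/2$. For $p$ odd, let $\varepsilon=0$.

\begin{maintheorem}\label{square}
There is a homotopy cartesian square of spectra
$$
\begin{CD}
sl_1S@>\ell>> S\\
@VVV @VVV\\
j_\otimes@>\bar\varepsilon>> j,
\end{CD}
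$$
in which $\bar\varepsilon$ is the unique lift, up to homotopy, of $j_\otimes\xr{\kappa}L\xr{\varepsilon}L$.
\end{maintheorem}

At odd primes the bottom map is null, and the result takes the following form.

\begin{maincorollary}\label{odd}
For $p$ odd there is an equivalence of spectra
$$
sl_1S\simeq\tau_{\geq1}j\vee\fib(S\to j).
$$
In particular, $H^*(\Sigma sl_1S;\F_p)$ is the direct sum of the modules $H^*(\Sigma\tau_{\geq1}j;\F_p)$ and $H^{>0}(j;\F_p)$ over the Steenrod algebra.
\end{maincorollary}

At $p=2$ Sullivan's splitting does not deloop \cite{Ma,CLM}, and Theorem \ref{square} shows that the single class $\varepsilon$ accounts for the extension. At all primes the theorem reduces the classification of the maps $f$ above to stable cohomotopy and $j$-theory.

\begin{maincorollary}\label{MV}
For every spectrum $\mathbf A$ there is a natural long exact sequence
$$
\cdots\to[\mathbf A,S\vee j_\otimes]\to[\mathbf A,j]\to[\mathbf A,\Sigma sl_1S]\to[\mathbf A,\Sigma S\vee\Sigma j_\otimes]\to[\mathbf A,\Sigma j]\to\cdots.
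$$
\end{maincorollary}

For a suspension spectrum the middle term is the $p$-primary group of oriented stable spherical fibrations. For the spectra underlying the classical cobordism theories the cohomotopy terms vanish. Say that $\mathbf A$ has \emph{finite height} if $\mathbf A\wedge W$ has bounded above homotopy for some nonzero finite $p$-local spectrum $W$. Examples are $ko$, $ku$, $\mathit{tmf}$ and $BP\langle n\rangle$, together with their suspensions and connective covers, see \cite{MR}. The next result says that such spectra support no higher analogue of the $J$-homomorphism.

\begin{maincorollary}\label{height}
If $\mathbf A$ has finite height, then $[\mathbf A,\Sigma sl_1S]\cong[\mathbf A,\Sigma\fib(\bar\varepsilon)]$. Every map $\mathbf A\to\Sigma sl_1S$ becomes null after $K(n)$-localization for all $n\geq2$, and its image in homotopy contains no nonzero element of the cokernel of $J$.
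\end{maincorollary}

\begin{maincorollary}\label{BU}
For $p$ odd, the group of homotopy classes of infinite loop maps $BU\to BSF^\wedge_p$ is a free $\Z_p$-module of rank one, generated by the $J$-homomorphism.
\end{maincorollary}

The map $\ell$ comes from the torus action on iterated topological Hochschild homology. For a spectrum $Z$ with underlying space $A$, the $\T^n$-space $\Omega^\infty(Z\wedge\T^n_+)$ is identified in \cite[Section 4.1]{Sch} with $\Map(\T^n,B^nA)$. Passing to homotopy fixed points gives a map $B^nA\to\Map(B\T^n,A)$, and the target depends only on the \emph{space} $A$. For $A=SF$ the target consists of components of the infinite loop space of $\operatorname{TH}^{(n)}(S)^{h\T^n}=S^{B\T^n}$. By the Segal conjecture, this spectrum has the $n$-sphere as a retract. We thus obtain maps $B^nSF\to QS^n$, and $\ell$ is their limit as $n$ tends to infinity.

These torus fixed points were introduced with chromatic redshift in mind \cite{BCD,CDD,Ro}, and they were computed for the sphere in \cite{CDD}. The case $n=1$ of our construction is suggested by the calculation of $TC(S)$ in \cite{BHM}. The closest earlier work is Rezk's logarithm $gl_1R\to L_{K(n)}R$ \cite{Re}, which uses the Bousfield--Kuhn functor to turn an equivalence of spaces into a map of spectra. Our map is an analogue for the sphere that involves no chromatic localization. The strategy of testing an unstable self-map on homology goes back to the Kahn--Priddy theorem and to \cite{Ku1}. The algebra in Section \ref{units} has relatives in Oliver's integral logarithm \cite{Ol} and, rationally, in the work of Bouc and Th\'evenaz \cite{BT}.

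\subsection*{Organization of the paper}
Section \ref{torus} constructs a map of spectra $Z\to S$ from a map of spaces $\Omega^\infty Z\to\Omega^\infty S$. In Section \ref{burnside} we apply this to $Z=sl_1S$ and compute the result on classifying spaces of elementary abelian groups. Section \ref{units} contains the proofs of the theorems and their corollaries.

\subsection{Notation and conventions}
We write $\T$ for the circle group and $C_m$ for its subgroup of order $m$. For a space $X$ and a spectrum $Z$ we put $Z^X=F(X_+,Z)$ and $Z^0(X)=\pi_0Z^X$. Thus $\Omega^\infty Z^X=\Map(X,\Omega^\infty Z)$. A map of spaces $f\colon\Omega^\infty Z\to\Omega^\infty Z'$ induces a natural function $Z^0(X)\to Z'^0(X)$, again written $f$. It is additive if $f$ is an $H$-map.

Suppose that $X$ has finite type and that the homotopy groups of $Z$ are finitely generated $\Z_p$-modules. Then $\pi_kZ^X$ is an inverse limit, over the skeleta of $X$, of finitely generated $\Z_p$-modules. We give it the resulting compact topology. All $\lim^1$ terms below vanish by compactness.

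\subsection{Burnside rings}\label{rings}
For a finite $p$-group $G$, let $\A(G)$ be the Burnside ring tensored with $\Z_p$, and let $\I(G)$ be its augmentation ideal. The Segal conjecture \cite{Ca} identifies $S^0(BG)$ with $\A(G)$, and hence $(sl_1S)^0(BG)$ with the multiplicative group $1+\I(G)$.

We only use abelian groups. The \emph{mark} $x(K)\in\Z_p$ of $x\in\A(G)$ at a subgroup $K$ is defined by counting $K$-fixed points. The marks are ring homomorphisms, they are all congruent modulo $p$, and they identify $\A(G)\otimes\Q$ with $\prod_{K\subseteq G}\Q_p$. The transfer of the cohomology theory $sl_1S$ is multiplicative induction, $Y\mapsto\Map_H(G,Y)$ on $H$-sets. It therefore satisfies
\begin{equation}\label{normmark}
(\tr_H^Gu)(G)=u(H)\qquad\text{for }u\in1+\I(H).
\end{equation}
See \cite{tD} for these facts. We write $\log$ for the $p$-adic logarithm on $1+p\Z_p$. It is injective for $p$ odd. For $p=2$ it has kernel $\{\pm1\}$ and image $4\Z_2$.

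\section{Torus fixed points and deloopings}\label{torus}

\subsection{The Segal conjecture for the circle}
For a finite subgroup $C\subset\T$, the map $BC\to B\T$ is a principal $\T/C$-bundle. Its transfer induces a map
$$
t_C\colon\Sigma Z^{BC}\to Z^{B\T},
$$
natural in the spectrum $Z$. We write $t\colon\Sigma Z\to Z^{B\T}$ in the case of the trivial group. Transfers are transitive and commute with pullback of bundles. In particular $t=t_C\circ\tr_1^C$.

Let $\nu\colon\Sigma\Sigma^\infty B\T_+\to S^{B\T}$ be the norm map. It is adjoint to the transfer of $1$ along the diagonal $B\T\to B\T\times B\T$, viewed as a circle bundle. Let $\inf\colon S^{B(\T/C_p)}\to S^{B\T}$ be induced by the quotient homomorphism.

\begin{lemma}\label{retraction}
There is a map $r\colon S^{B\T}\to\Sigma S$ such that $r\circ\inf$ is null and $r\circ\nu$ is induced by the projection of $B\T$ to a point. For every finite $p$-group $G$, the homomorphism $r_*\colon\pi_1S^{B(G\times\T)}\to\A(G)$ is continuous.
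\end{lemma}

\begin{proof}
The cofiber of $\nu$ is the Tate spectrum $S^{t\T}$, whose $p$-completion is $(S^{tC_p})^{h(\T/C_p)}$ by \cite[Lemma II.4.2]{NS}. The Segal conjecture for $C_p$ says that the map $S\to S^{tC_p}$ is an equivalence, and this map is $\T/C_p$-equivariant for the trivial action on $S$. Hence $\inf$ identifies $S^{B(\T/C_p)}$ with the $p$-completed cofiber of $\nu$. So
$$
(\nu,\inf)\colon(\Sigma\Sigma^\infty B\T_+)^\wedge_p\vee S^{B(\T/C_p)}\to S^{B\T}
$$
is an equivalence, and we use it to define $r$. After applying $\pi_1(-)^{BG}$ it becomes a continuous bijection of compact groups. Its inverse is therefore continuous, and so is $r_*$.
\end{proof}

\subsection{The delooping operator}
By suspending $r$ we obtain maps $(\Sigma^iS)^{B\T}\to\Sigma^{i+1}S$ for all integers $i$.

\begin{definition}
Given a based map $f\colon\Omega^\infty Z\to\Omega^\infty\Sigma^iS$, let $Df$ be the composite
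$$
\Omega^\infty\Sigma Z\xr{t}\Map(B\T,\Omega^\infty Z)\xr{f_*}\Map(B\T,\Omega^\infty\Sigma^iS)\xr{r}\Omega^\infty\Sigma^{i+1}S.
$$
Let $Pf=\Omega Df\colon\Omega^\infty Z\to\Omega^\infty\Sigma^iS$.
\end{definition}

The map $Pf$ is a loop map, and hence an $H$-map. Since $t$ and $r$ commute with desuspension, we have $\Omega Df\simeq D\Omega f$. By induction,
\begin{equation}\label{iterate}
P^nf\simeq\Omega^nD^nf .
\end{equation}
Thus each application of $P$ replaces $f$ by a map that can be delooped once more.

\begin{proposition}\label{limit}
Let $Z$ be a $0$-connected spectrum whose homotopy groups are finite $p$-groups, and let $f\colon\Omega^\infty Z\to\Omega^\infty S$ be a based map. There are a map of spectra $\ell\colon Z\to S$ and integers $n_1<n_2<\cdots$ such that
$$
\ell(z)=\lim_{k\to\infty}(P^{n_k}f)(z)\quad\text{in }\A(G)
$$
for every finite $p$-group $G$ and every $z\in Z^0(BG)$.
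\end{proposition}

\begin{proof}
The spectrum $\Sigma^nZ$ is $n$-connected, so the counit $\Sigma^\infty\Omega^\infty\Sigma^nZ\to\Sigma^nZ$ has $(2n+1)$-connected fiber. The composite
$$
\Sigma^\infty\Omega^\infty\Sigma^nZ\to\Sigma^nS\to\Sigma^n\tau_{\leq n}S,
$$
in which the first map is adjoint to $D^nf$, therefore factors through the counit. This gives a map of spectra $\ell_n\colon Z\to\tau_{\leq n}S$. By \eqref{iterate}, $\Omega^\infty\ell_n$ is homotopic to the truncation of $P^nf$.

Each group $[Z,\tau_{\leq m}S]$ is finite. By a diagonal argument we can choose the $n_k$ so that, for every $m$, the image of $\ell_{n_k}$ in this group is eventually constant. The limiting values define an element of $\lim_m[Z,\tau_{\leq m}S]$, which we lift to a map $\ell$. For each $m$, the elements $\ell(z)$ and $(P^{n_k}f)(z)$ then have the same image in $(\tau_{\leq m}S)^0(BG)$ for all large $k$. The map from $\A(G)$ to the product of these groups is a continuous injection of a compact group, so the asserted convergence follows.
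\end{proof}

We now specialize to $Z=sl_1S$ and the based map
$$
f_0\colon\Omega^\infty sl_1S\to\Omega^\infty S,\qquad u\mapsto u-1.
$$
For the rest of the paper, $\ell\colon sl_1S\to S$ denotes a map provided by Proposition \ref{limit} for $f_0$. Our results hold for any such choice.

\section{The logarithm on Burnside rings}\label{burnside}

\subsection{Approximation by finite cyclic groups}
Let $G$ be a finite abelian $p$-group and let $C=C_{p^N}$ with $N\geq1$. The composite $r\circ t_C$ induces a $\Z_p$-linear map
$$
\rho_N\colon\A(G\times C)\to\A(G).
$$
We write $\Gamma_\chi\subset G\times C$ for the graph of a homomorphism $\chi$ from a subgroup of $G$ to $C$.

\begin{lemma}\label{rho}
For $y\in\A(G\times C)$ we have
$$
\rho_N(y)(G)=p^{-N}\sum_{\chi\colon G\to C}\bigl(y(\Gamma_\chi)-y(\Gamma_\chi\cdot C_p)\bigr).
$$
\end{lemma}

\begin{proof}
It suffices to consider an orbit $y=[(G\times C)/K]$. Suppose first that $K$ contains $C_p$. Then $y$ is inflated from $G\times C/C_p$. The bundle $BC\to B\T$ is the pullback of $B(C/C_p)\to B(\T/C_p)$, so $t_C(y)$ lies in the image of $\inf$ and $\rho_N(y)=0$. The right hand side vanishes term by term.

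Otherwise $K$ is the graph of a homomorphism $\chi\colon H\to C$ with $H\subseteq G$. By transitivity, $t_C(y)$ is obtained by transferring $1$ along the graph $BH\to BH\times B\T$, and then transferring from $H$ to $G$. The graph is the pullback of the diagonal of $B\T$ along $B\chi\times1$. So the first transfer is the class $\nu\circ B\chi$, which $r$ sends to $1\in\A(H)$. Being a map of spectra, $r$ commutes with the second transfer, and hence $\rho_N(y)=[G/H]$. Both sides of the formula are now equal to $1$ if $H=G$, and to $0$ otherwise.
\end{proof}

The circle $\T/C$ acts on $X=BG\times BC$. Let $a,\mathrm{pr}\colon\T/C\times X\to X$ be the action and the projection. For any spectrum $Z$ and any $w\in Z^0(X)$, put
$$
\partial w=a^*w-\mathrm{pr}^*w\ \in\ \ker\bigl(Z^0(\T/C\times X)\to Z^0(X)\bigr)=\pi_1Z^X .
$$
For $Z=S$ this kernel is an ideal of square zero, so $\partial$ is a $\Z_p$-linear derivation. Directly from the definition,
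\begin{equation}\label{partial}
f_*(\partial w)=\partial f(w)\ \text{ if $f$ is an $H$-map},\qquad (f_0)_*(\partial w)=w^{-1}\partial w .
\end{equation}
In the second formula, $\partial$ is formed in $sl_1S$ on the left and in $S$ on the right.

\begin{lemma}\label{approx}
Let $f\colon\Omega^\infty Z\to\Omega^\infty S$ be a based map, let $z\in Z^0(BG)$, and put $w_N=\tr_G^{G\times C_{p^N}}z$. Suppose that $y_N\in\A(G\times C_{p^N})$ satisfies $f_*(\partial w_N)=\partial y_N$ for each $N$. Then
$$
(Pf)(z)=\lim_{N\to\infty}\rho_N(y_N).
$$
\end{lemma}

\begin{proof}
Write $C=C_{p^N}$, and let $\res_N$ denote restriction from $B(G\times\T)$ to $B(G\times C)$. The pullback of the principal bundle $BC\to B\T$ to its own total space is trivial. Hence $\res_Nt_C(w)$ is the transfer of $a^*w=\mathrm{pr}^*w+\partial w$ along $\mathrm{pr}$. This equals $\eta w\pm\partial w$, with a sign that depends only on conventions. In every cohomology theory we therefore have
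$$
2\res_Nt_C(w)=\pm2\partial w .
$$

Put $b=f_*t(z)\in\pi_1S^{B(G\times\T)}$, so that $(Pf)(z)=r_*b$. Since $t(z)=t_C(w_N)$ and $f_*$ is a homomorphism on $\pi_1$, we get
$$
2\res_Nb=\pm2f_*(\partial w_N)=\pm2\partial y_N=2\res_Nt_C(y_N).
$$
The map $\operatorname{colim}_NBC_{p^N}\to B\T$ is a mod $p$ homology equivalence. So the compact group $\pi_1S^{B(G\times\T)}$ is the inverse limit of the groups $\pi_1S^{B(G\times C_{p^N})}$, and $2t_{C_{p^N}}(y_N)$ converges to $2b$. Applying the continuous map $r_*$ shows that $2\rho_N(y_N)$ converges to $2(Pf)(z)$. The result follows because $\A(G)$ is a finitely generated free $\Z_p$-module.
\end{proof}

\subsection{Elementary abelian groups}
We can now compute $\ell$ on the units that restrict trivially to all proper subgroups.

\begin{proposition}\label{formula}
Let $V$ be an elementary abelian $p$-group of rank $d\geq1$. If $u\in1+\I(V)$ satisfies $u(W)=1$ for all proper subgroups $W$, then
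$$
\ell(u)(V)=\gamma_d\log u(V),\qquad\text{where }\gamma_d=\prod_{i\geq d-1}(1-p^i).
$$
\end{proposition}

Observe that $\gamma_1=0$, whereas $\gamma_d$ is a $p$-adic unit for $d\geq2$.

\begin{proof}
Put $\lambda=\log u(V)$ and $G_m=V\times(C_p)^m$. Define
$$
g_0(m)=\lambda,\qquad g_n(m)=\bigl((P^nf_0)(\tr_V^{G_m}u)\bigr)(G_m)\quad\text{for }n\geq1 .
$$
We claim that
\begin{equation}\label{recursion}
g_{n+1}(m)=p^mg_n(m)-p^{d+m-1}g_n(m+1)
\end{equation}
for all $n,m\geq0$. By induction on $n$ this gives
$$
g_n(m)=p^{nm}\lambda\prod_{i=0}^{n-1}(1-p^{d-1+i}).
$$
The proposition then follows from Proposition \ref{limit} on taking $m=0$.

To prove the claim, fix $m$ and put $\Lambda=G_m\times C_{p^N}$ and $w_N=\tr_V^\Lambda u$. The restriction of $u$ to every proper subgroup of $V$ is trivial. For $K\subseteq\Lambda$ the double coset formula therefore gives
\begin{equation}\label{coset}
\res_Kw_N=\begin{cases}(\tr_V^Ku)^{[\Lambda:K]}&\text{if }V\subseteq K,\\ 1&\text{otherwise.}\end{cases}
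\end{equation}
We shall find elements $y_N$ that satisfy the hypothesis of Lemma \ref{approx} for $f=P^nf_0$ and $z=\tr_V^{G_m}u$, and whose marks at elementary abelian subgroups $K$ are
\begin{equation}\label{ymarks}
y_N(K)=\begin{cases}[\Lambda:K]\,g_n(\operatorname{rank}K/V)&\text{if }V\subseteq K,\\ 0&\text{otherwise.}\end{cases}
\end{equation}

If $n\geq1$, then $P^nf_0$ is an $H$-map. We take $y_N=(P^nf_0)(w_N)$ and use \eqref{partial} and \eqref{coset}.

Now let $n=0$. Since $Pf_0$ is additive, replacing $u$ by $u^{p^k}$ multiplies both sides of \eqref{recursion} by $p^k$. We may thus assume that $u(V)\in1+p^{d+m+3}\Z_p$. Let $y_N\in\A(\Lambda)\otimes\Q$ be the element whose marks are $\log w_N(K)$. By \eqref{normmark} and \eqref{coset}, these marks equal $[\Lambda:K]\lambda$ if $V\subseteq K$, and $0$ otherwise. By M\"obius inversion in the lattice of subgroups, the coefficient of $[\Lambda/K]$ in $y_N$ is
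$$
\frac1{[\Lambda:K]}\sum_{K'\supseteq K}\mu(K,K')\,y_N(K')=\lambda\sum_{K'\supseteq KV}\frac{\mu(K,K')}{[K':K]}.
$$
The M\"obius function vanishes unless $K'/K$ is elementary abelian, in which case $[K':K]$ divides $p^{d+m+1}$. Hence $y_N\in p^2\A(\Lambda)$ for all $N$. The exponential series of $y_N$ therefore converges in $\A(\Lambda)$, and comparing marks gives $\exp y_N=w_N$. As $\partial$ is a $\Z_p$-linear derivation, $w_N^{-1}\partial w_N=\partial y_N$. By \eqref{partial}, this is the hypothesis of Lemma \ref{approx}.

In both cases we now apply Lemma \ref{rho}. There are $p^{d+m}$ homomorphisms $\chi\colon G_m\to C_{p^N}$, and $\Gamma_\chi\cdot C_p=G_m\times C_p$ for each of them. The graph $\Gamma_\chi$ contains $V$ for exactly $p^m$ of them. By \eqref{ymarks},
$$
\rho_N(y_N)(G_m)=p^{-N}\bigl(p^m\cdot p^Ng_n(m)-p^{d+m}\cdot p^{N-1}g_n(m+1)\bigr).
$$
This is independent of $N$, and Lemma \ref{approx} gives \eqref{recursion}.
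\end{proof}

\section{The spectrum of units}\label{units}

The proof of Theorem \ref{main} runs as follows. The spectra $c_\otimes$ and $c$ have the same underlying space, so $\ell$ induces a self-map of this space. Its cohomology is detected by elementary abelian groups $V$. It is therefore enough to show that the self-map is surjective on homotopy classes of maps from $BV$. These form a lattice in $\A(V)$, and Proposition \ref{formula} allows us to prove surjectivity by comparing volumes.

\subsection{The image and the cokernel of $J$}
We first recall some classical facts. Let $q$ be an integer that generates $\Z_p^\times$ topologically if $p$ is odd, and let $q=3$ if $p=2$. Then $L$ is the homotopy equalizer of the $E_\infty$ self-maps $\psi^q$ and $1$ of $KO^\wedge_p$. The map $\pi_iS\to\pi_iL$ is injective for $i\leq1$ and surjective for $i\geq2$. For $p$ odd it is also surjective for $i=0,1$. The images of the complex $J$-homomorphism in the groups $\pi_{4k-1}L$ are cyclic of unbounded order, and for $p$ odd they are the whole groups. See \cite{Ad,Bo1,Ra}.

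Write $\Cok=\Omega^\infty c$. Subtracting $1$ identifies $\Omega^\infty c_\otimes$ with $\Cok$, compatibly with $f_0$. Let $J_p$ be the $p$-completed fiber of $\psi^q-1\colon BO\to B\Spin$, and regard $SF$ and $\Spin$ as $p$-completed. We use Sullivan's splitting in the following form, see \cite[V.4, VIII.3]{MQR} and \cite[Chapter 5]{MM}.

\begin{theorem}[Sullivan]\label{sullivan}
There is a map $\alpha\colon J_p\to SF$ whose composite with $\Spin\to J_p$ is the $J$-homomorphism, and whose composite with $SF\to\Omega^\infty j_\otimes$ is a weak equivalence. Consequently, $SF\simeq J_p\times\Cok$ as spaces.
\end{theorem}

In particular $\Cok$ is a retract of the base point component of $\Omega^\infty S$. By a theorem of Bousfield \cite{Bo2}, the $K(1)$-localization of a spectrum is a functor of its underlying based space. Hence $c_\otimes$ is $K(1)$-acyclic, as $c$ is, and the $K(1)$-localizations of $sl_1S$ and $j_\otimes$ are identified with $L$. This defines $\kappa\colon j_\otimes\to L$.

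\begin{lemma}\label{kappa}
The map $\kappa$ is an isomorphism on $\pi_i$ for $i\geq3$. For $p$ odd it induces an equivalence $j_\otimes\simeq\tau_{\geq1}j$.
\end{lemma}

\begin{proof}
Since $\pi_3KO=0$, the spectrum $\tau_{\geq3}j_\otimes=\tau_{\geq3}gl_1L$ is the fiber of a self-map of $\tau_{\geq4}gl_1KO^\wedge_p$. By Adams and Priddy \cite{AP}, the latter spectrum is equivalent to $\tau_{\geq4}KO^\wedge_p$. The $K(1)$-localization of the fiber is the fiber of the induced self-map of $KO^\wedge_p$, and this has the same homotopy groups in degrees at least three. For $p$ odd, both $j_\otimes$ and $\tau_{\geq1}j$ are $2$-connected.
\end{proof}

Let $V$ be an elementary abelian $p$-group. Since $\Cok$ is a retract, $c^0(BV)$ injects into $\A(V)$. Its image is an ideal, which we denote by $M(V)$. Likewise $c_\otimes^0(BV)$ is identified with the multiplicative group $1+M(V)$.

The elements of $M(V)$ map to zero in the $p$-adic $K$-theory of $BV$, which is $R(V)\otimes\Z_p$ by \cite{AS}. The character of a permutation representation is given by the marks at cyclic subgroups. Therefore
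\begin{equation}\label{cyclic}
x(W)=0\qquad\text{for $x\in M(V)$ and $W\subseteq V$ cyclic.}
\end{equation}

\begin{lemma}\label{torsionfree}
If $u\in1+M(V)$ and $\log u(W)=0$ for all $W\subseteq V$, then $u=1$.
\end{lemma}

\begin{proof}
This is clear for $p$ odd, so let $p=2$ and suppose that $u\neq1$. All marks of $u$ are $\pm1$. After restricting to a minimal subgroup at which the mark is $-1$, we may assume that $u(V)=-1$ and that all other marks are $1$. By \eqref{cyclic}, $V$ has rank at least two.

These are the marks of the map $-1$ on the one-point compactification of the real regular representation $U$ of $V$. So $u$ is the image under the $J$-homomorphism of the class
$$
\xi=\eta\cdot[U]\ \in\ [BV,O]=KO^{-1}(BV)=RO(V)/2 .
$$
Here we use the completion theorem \cite{AS}. The class $\xi$ is nonzero. It restricts to zero on every cyclic subgroup, because there $U$ becomes an even multiple of the regular representation. Hence $\xi$ lifts to $SO$, and then to $\Spin$, since the obstruction in $H^1(BV;\Z/2)$ is detected on cyclic subgroups.

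As $u$ comes from $c_\otimes$, its image in $j_\otimes^0(BV)$ is trivial. By Theorem \ref{sullivan}, the lift of $\xi$ becomes null in $J_2$. The fiber sequence $O\to\Spin\to J_2$ then shows that $\xi$ lies in the image of $\psi^3-1$ on $KO^{-1}(BV)$. But $\psi^3$ fixes $\eta$ and all real line bundles, so this image is zero. This is a contradiction.
\end{proof}

\subsection{Comparison of the two infinite loop structures}
Because $c_\otimes$ is $K(1)$-acyclic, the composite $c_\otimes\to sl_1S\xr{\ell}S\to L$ is null. Because $c_\otimes$ is also $0$-connected, we obtain a map of cofiber sequences
\begin{equation}\label{ladder}
\begin{CD}
c_\otimes@>>> sl_1S@>>> j_\otimes\\
@VV\ell'V @VV\ell V @VV\bar\ell V\\
c@>>> S@>>> j.
\end{CD}
\end{equation}
In particular $\ell$ maps $1+M(V)$ into $M(V)$.

\begin{proposition}\label{bijective}
The homomorphism $\ell\colon1+M(V)\to M(V)$ is bijective for every elementary abelian $p$-group $V$.
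\end{proposition}

\begin{proof}
Write $M=M(V)$. The ideal $M\otimes\Q$ of $\prod_W\Q_p$ is a coordinate subspace $\Q_p^{\mathcal S}$, for some set $\mathcal S$ of subgroups of $V$. By \eqref{cyclic}, every member of $\mathcal S$ has rank at least two. Fix a Haar measure on $\Q_p^{\mathcal S}$, in which $M$ is a lattice.

Taking logarithms of marks defines a homomorphism $\log\colon1+M\to\Q_p^{\mathcal S}$, which is injective by Lemma \ref{torsionfree}. The derivative of the logarithm at a unit is a unit, so the map $x\mapsto\log(1+x)$ is locally an isometry on $M$. Its image $M'$ is thus a lattice of the same volume as $M$. There is a unique $\Q_p$-linear endomorphism $E$ of $\Q_p^{\mathcal S}$ such that $\ell=E\circ\log$ on $1+M$.

Given $W\in\mathcal S$, choose $u\in1+M$ with $\log u(W)\neq0$ and with all other marks equal to $1$. This is possible because $M$ is a lattice. If $W'$ does not contain $W$, then $u$ restricts trivially to $W'$, and so $\ell(u)(W')=0$. Applying Proposition \ref{formula} to the restriction of $u$ to $W$ gives
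$$
\ell(u)(W)=\gamma_{\operatorname{rank}W}\log u(W).
$$
So $E$ is triangular with respect to inclusion of subgroups, and its diagonal entries are units. It follows that $E$ preserves volume. The image $E(M')$ of $\ell$ is a sublattice of $M$ of the same volume as $M$, and hence is equal to $M$. Injectivity follows from that of $E$ and $\log$.
\end{proof}

\noindent\textit{Proof of Theorem \ref{main}.}
We may regard $h=\Omega^\infty\ell'$ as a self-map of $\Cok$. By Proposition \ref{bijective}, composition with $h$ is surjective on $[BV,\Cok]$ for all elementary abelian $V$.

The mod $p$ cohomology of a symmetric group is detected on its elementary abelian $p$-subgroups \cite[Section 3]{Qu}. By the Barratt--Priddy--Quillen theorem, every nonzero class in $H^*(Q_0S^0;\F_p)$ is therefore detected by a map from some $BV$. The same holds for the retract $\Cok$.

Let $x\in H^*(\Cok;\F_p)$ be nonzero, and choose $g\colon BV\to\Cok$ with $g^*x\neq0$. Since $g$ factors through $h$ up to homotopy, $h^*x\neq0$. Thus $h^*$ is injective, and it is an isomorphism because the cohomology groups are finite. Now $\Cok$ is a connected $H$-space whose homotopy groups are finite $p$-groups. It follows that $h$ is a weak equivalence. As $c_\otimes$ and $c$ are connective, $\ell'$ is an equivalence of spectra.\qed

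\medskip
To identify the map $\bar\ell$ we use the following well-known consequence of the theorem of T.~Y.~Lin \cite{Li} that $F(H\F_p,S)$ is contractible.

\begin{lemma}\label{nomaps}
If $\mathbf A$ has finite height, then $F(\mathbf A,S)$ is contractible.
\end{lemma}

\begin{proof}
Call $Z$ \emph{negligible} if $F(Z,S)$ is contractible. Negligible spectra form a localizing subcategory. Since $S$ is $H\F_p$-local, this subcategory contains all $H\F_p$-acyclic spectra, and it contains $Z$ whenever it contains $Z/p$. By Lin's theorem it contains all Eilenberg--Mac Lane spectra, and hence all bounded above spectra.

The finite $p$-local spectra $W$ for which $\mathbf A\wedge W$ is negligible thus form a nonzero thick subcategory. By \cite{HS}, it consists of the spectra of type at least $n$, for some $n$. Suppose that $n>0$, and choose $W$ of type $n-1$ with a $v_{n-1}$ self-map $v$, taking $v=p$ if $n=1$. Then $\mathbf A\wedge W/v$ is negligible, and $\mathbf A\wedge v^{-1}W$ is $H\F_p$-acyclic. So $\mathbf A\wedge W$ is negligible, which is a contradiction. Hence $n=0$.
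\end{proof}

\noindent\textit{Proof of Theorem \ref{square}.}
By Theorem \ref{main}, the right hand square of \eqref{ladder} is homotopy cartesian. The fiber of $j\to L$ has no homotopy in positive degrees, so $\bar\ell$ is determined by its composite to $L$. This composite equals $x\circ\kappa$ for a unique $x\in[L,L]=\pi_0L$. We must show that $x=\varepsilon$.

The complex $J$-homomorphism is a map of spectra $\Sigma^{-1}bu\to sl_1S$, where $bu=\tau_{\geq2}ku$. Its composite with $\ell$ is null by Lemma \ref{nomaps}. By Lemma \ref{kappa}, $x$ therefore annihilates elements of $\pi_*L$ of arbitrarily large order. So $x$ is a torsion class. This finishes the proof for $p$ odd, where $\pi_0L=\Z_p$.

Let $p=2$. If $x$ were zero, then $\ell$ would lift to $c$, and it would map all of $1+\I(V)$ into $M(V)$. We show that this fails for $V=C_2\times C_2$. By \eqref{cyclic} and Propositions \ref{formula} and \ref{bijective}, every element of $M(V)$ has its mark at $V$ in $4\Z_2$. Let $H\subset V$ have order two, and put
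$$
u=1+2[V/H]-[V/1],\qquad v=\res_Hu .
$$
Then $u(H)=5$, and all other marks of $u$ are $1$. Since $\gamma_1=0$, Proposition \ref{formula} gives $\ell(v)=0$. The marks of $\tr_H^Vv$ are $5$ at $V$, $25$ at $H$, and $1$ elsewhere. Hence $u'=u^{-2}\tr_H^Vv$ has mark $5$ at $V$ and $1$ elsewhere. As $\ell$ commutes with transfers,
$$
-2\,\ell(u)(V)=\ell(u')(V)=\gamma_2\log5 .
$$
The right hand side has $2$-adic valuation two, so $\ell(u)(V)\notin4\Z_2$. Thus $x\neq0$, and $x=\varepsilon$.\qed

\subsection{Classifying maps of commutative Thom spectra}
Corollary \ref{MV} is the Mayer--Vietoris sequence of the square in Theorem \ref{square}. We deduce the remaining corollaries in turn.

\medskip
\noindent\textit{Proof of Corollary \ref{odd}.}
The pullback of $S\to j$ along the null map is $j_\otimes\vee c$, and $j_\otimes\simeq\tau_{\geq1}j$ by Lemma \ref{kappa}. The map $S\to j$ is surjective in mod $p$ cohomology, so $H^*(\Sigma c;\F_p)$ is its kernel $H^{>0}(j;\F_p)$.\qed

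\medskip
\noindent\textit{Proof of Corollary \ref{height}.}
Theorem \ref{square} gives a fiber sequence
$$
\fib(\bar\varepsilon)\to sl_1S\xr{\ell}S,
$$
and the first statement follows from Lemma \ref{nomaps}. The spectra $j$ and $j_\otimes$ agree with $L$ in degrees at least three. So they are $K(n)$-acyclic for $n\geq2$, and hence so is $\fib(\bar\varepsilon)$. Finally, the image of $\pi_*\fib(\bar\varepsilon)$ is the kernel of $\ell_*$, and $\ell_*$ is injective on $\pi_*c_\otimes$ by Theorem \ref{main}.\qed

\medskip
\noindent\textit{Proof of Corollary \ref{BU}.}
For $p$ odd we have
$$
\Sigma\fib(\bar\varepsilon)\simeq\Sigma j_\otimes\vee j\simeq\tau_{\geq2}\Sigma L\vee\tau_{\geq0}L .
$$
The spectrum $bu$ is $1$-connected, and $bu\to KU$ is a $K(1)$-equivalence. So Corollary \ref{height} gives
$$
[bu,\Sigma sl_1S]\cong[KU,\Sigma L]\oplus[KU,L].
$$
Now $L$ is the fiber of $\psi^q-1$ on $KU^\wedge_p$. The operations in $p$-adic $K$-theory vanish in odd degrees, and in degree zero they form the completed group ring $\Z_p[[\Z_p^\times]]$. Multiplication by $\psi^q-1$ on this ring is injective with cokernel $\Z_p$. Hence $[KU,L]=0$ and $[KU,\Sigma L]\cong\Z_p$. The $J$-homomorphism is nonzero on $\pi_{2p-2}$, where its target has order $p$. It is therefore not divisible by $p$, and so it is a generator.\qed

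\begin{remark}
The Adams operations act trivially on the cokernel in this proof. So the argument also recovers the complex stable Adams conjecture \cite{Fr,BK} at odd primes.
\end{remark}

\end{document}
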